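\documentclass{amsart}
\usepackage{amssymb}
\usepackage{thmtools}
\usepackage[breaklinks]{hyperref}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\CC}{\mathrm{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\poly}{\Pi}
\newcommand{\tail}{\mathcal{T}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\num}{\mathcal{N}}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\declaretheorem[name=Theorem,numberwithin=section]{thm}
\declaretheorem[name=Lemma,sibling=thm]{lemma}
\declaretheorem[name=Proposition,sibling=thm]{proposition}
\declaretheorem[name=Remark,sibling=thm,style=remark]{remark}
\numberwithin{equation}{section}

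\begin{document}
\title[Polynomial approximation in the high-dimensional ball]{Polynomial approximation error measured in $\LL^q$ norms in the high-dimensional unit ball and the failure of the heat smoothing conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
In the Euclidean unit ball with weight $(1-\abs{x}^2)^\alpha$, the $\LL^2$ error of approximation by polynomials of degree $N$ obeys a Jackson inequality whose constant does not depend on the dimension.
We show that for every $q>2$ the $\LL^q$ analogue fails by a power of $N$, even for best approximation of Lipschitz functions.
The same construction disproves the heat smoothing conjecture of Mendel and Naor in $\LL^p$ for every $1<p<2$, on the discrete cube and in Gauss space, again by a power of the degree.
For linear approximation methods and $\alpha\geq0$ we find the exact dimension-independent loss for all $1<q<\infty$: it is of order $N^{\frac1\pi\arcsin\abs{1-2/q}}$.
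\end{abstract}
\maketitle

\section{Introduction}

By Jackson's theorem, polynomials of degree $N$ approximate a Lipschitz function on an interval with an error of order $N^{-1}$.
The same order holds in the classical weighted $\LL^q$ norms on the unit ball of any fixed dimension \cite[Ch.~12]{DaiXu}.
In the Hilbertian case the role of the dimension is also understood.
Let $B^d$ be the unit ball of $\Real^d$, let $\alpha>-1$ and let $\mu$ be the probability measure on $B^d$ with density proportional to $(1-\abs{x}^2)^\alpha$.
We write $\norm{\cdot}_q$ for the norm of $\LL^q(\mu)$, $\poly^d_N$ for the space of polynomials of degree at most $N$ and $S_N$ for the $\LL^2(\mu)$-orthogonal projector onto it, and we put
\begin{equation*}
E_N(u)_q := \inf_{P\in\poly^d_N}\norm{u-P}_q, \qquad \lambda_N := N(N+d+2\alpha).
\end{equation*}
The eigenvalue equation for orthogonal polynomials, in the weak form given in \cite[\S~2]{Figueroa}, yields
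\begin{equation}\label{L2}
E_N(u)_2 = \norm{u-S_N u}_2 \leq \lambda_N^{-1/2}\norm{\nabla u}_2.
\end{equation}
Figueroa \cite{Figueroa} passes from estimates of this type to bounds for $u-S_Nu$ in Sobolev norms, by an argument which is the same in all dimensions and with high-dimensional PDE among the intended applications.
Dimension-independent rates such as \eqref{L2} also govern polynomial regression in high dimension \cite{BK}.

Our aim is to decide whether \eqref{L2} survives for $q\neq2$ with a constant that does not depend on $d$.
The relevant exponent turns out to be
\begin{equation*}
\tau_q := \frac{2}{\pi}\arcsin\Bigl\lvert 1-\frac{2}{q}\Bigr\rvert \in [0,1), \qquad 1<q<\infty.
\end{equation*}
Our main result says that for $q>2$ a power of $N$ is lost, however the approximating polynomial is chosen.

\begin{thm}\label{thm:best}
For every $q\in(2,\infty)$ there exist $\delta_q,c,C>0$, depending only on $q$, with the following property.
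For all $N\in\Nat$, $d\geq CN^C$ and $\alpha>-1$ there is a nonconstant Lipschitz function $u$ on $B^d$ such that
\begin{equation*}
E_N(u)_q \geq c\,N^{\delta_q/2}\,\lambda_N^{-1/2}\norm{\nabla u}_\infty.
\end{equation*}
Moreover, $\delta_q\geq c_0\tau_q$ with an absolute constant $c_0>0$, and $\delta_q\to1$ as $q\to\infty$.
\end{thm}

The dual form of our question is a well-known problem.
On the cube $\{-1,1\}^n$ with the uniform probability, let $\num$ be the operator that multiplies the Walsh function $\prod_{j\in S}\varepsilon_j$ by $\abs{S}$.
On $\Real^n$ with the standard Gaussian measure, let $\num=-\Delta+x\cdot\nabla$.
In either setting the \emph{$k$-th tail space} consists of the functions orthogonal to all polynomials of degree less than $k$.
The \emph{heat smoothing conjecture} of Mendel and Naor \cite[Rem.~5.5]{MN}, \cite{HMO} asserts that for $1<p<\infty$ every $f$ in the $k$-th tail space of the cube satisfies
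\begin{equation}\label{conjecture}
\norm{e^{-t\num}f}_p\leq C_p\,e^{-c_pkt}\norm{f}_p \quad (t>0),
\qquad\text{and hence}\qquad
\norm{\num f}_p\geq c_p'\,k\norm{f}_p,
\end{equation}
with positive constants independent of $n$ and $k$.
Both inequalities are false.

\begin{thm}\label{thm:heat}
Let $1<p<2$ and $q=p/(p-1)$.
There exists $C=C(p)$ such that for every $k\in\Nat$ there are $n\in\Nat$ and a real-valued $f\neq0$ in the $k$-th tail space of $\{-1,1\}^n$ with
\begin{equation*}
\norm{\num f}_p\leq C\,k^{1-\delta_q}\norm{f}_p.
\end{equation*}
The same holds in Gauss space.
\end{thm}

The results on \eqref{conjecture} known to us all pointed the other way.
An argument of Meyer \cite{Meyer}, \cite[\S~5]{MN} gives the second inequality with $\sqrt{k}$ in place of $k$ when $p\geq2$.
Mendel and Naor obtained some positive power of $k$ for every $p\in(1,\infty)$, and Eskenazis and Ivanisvili \cite{EI1} obtained explicit powers from complex hypercontractivity.
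The conjecture holds for $k=1$ and for $\{-1,0,1\}$-valued functions \cite{HMO}.
The Gaussian version of the second inequality holds for $n=1$ \cite{EI2}.
Since $1-\delta_q\to0$ as $p\to1$, \autoref{thm:heat} shows that no fixed power of $k$ is valid for all $p>1$; in particular, Meyer's bound does not extend to that range.
For the companion problem of dimension-free Markov--Bernstein inequalities we refer to \cite{EI1,Kosov}.

Projectors and their filtered variants are linear, and for linear methods we can give a complete answer.

\begin{thm}\label{thm:linear}
Let $1<q<\infty$.
There exist $c,C>0$, depending only on $q$, such that the following holds for all $N\in\Nat$.
\begin{enumerate}
\item\label{it:upper} For all $d\in\Nat$ and $\alpha\geq0$ there is a linear operator $T_N$ with range in $\poly^d_N$ such that, for all Lipschitz $u$,
\begin{equation*}
\norm{u-T_Nu}_q\leq C\,N^{\tau_q/2}\,\lambda_N^{-1/2}\norm{\nabla u}_q.
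\end{equation*}
\item\label{it:lower} If $d$ is large enough in terms of $N$ and $q$, then for every $\alpha>-1$ and every linear map $T$ from the polynomials to $\poly^d_N$ there is a polynomial $u$ with
\begin{equation*}
\norm{u-Tu}_q> c\,N^{\tau_q/2}\,\lambda_N^{-1/2}\norm{\nabla u}_q.
\end{equation*}
\end{enumerate}
\end{thm}

By part \ref{it:upper}, the exponent $\delta_q$ of \autoref{thm:best} is optimal up to an absolute factor for all $q>2$, and asymptotically optimal as $q\to\infty$.
We stress that \autoref{thm:best} does not follow from part \ref{it:lower}.
Indeed, best approximation can be much better than every linear method.

\begin{thm}\label{thm:small}
Let $1<q<2$.
There exists $C=C(q)$ such that for all $d,N\in\Nat$, $\alpha\geq0$ and Lipschitz $u$,
\begin{equation*}
E_N(u)_q\leq C\,N^{\min(\tau_q,\tau_{2q})/2}\,\lambda_N^{-1/2}\norm{\nabla u}_q.
\end{equation*}
\end{thm}

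Here $\tau_{2q}<\tau_q$ for $q<3/2$, and as $q\to1$ we have $\tau_{2q}\to0$ while $\tau_q\to1$.

Theorems \ref{thm:best} and \ref{thm:heat} rest on the construction of a bounded, slowly varying function which is close in $\LL^p$, $p<2$, to a tail space of much higher degree than its smoothness suggests.
It has two steps.
First, sums of independent rare bumps are controlled by the norm of $\LL^2+\LL^p$, as in Rosenthal's work \cite{Rosenthal}.
In that norm a family of exponentials stays bounded on a whole strip of complex exponents, and the maximum principle carries closeness to the tail space from high frequencies down to low ones.
This gains a large constant factor.
Second, we compose the resulting function with itself many times, and take products of independent copies to keep the errors from accumulating.
Iterated composition and amplification by products are familiar from the study of Boolean functions \cite{ODonnell,Sherstov}.

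The upper bound in \autoref{thm:linear} adapts the use of semigroup holomorphy made in \cite{MN,EI1}.
The angle $\arcsin\abs{1-2/q}$ is classical in the theory of the Ornstein--Uhlenbeck semigroup and its multipliers \cite{Epperson,GMMST}.
What we add is that it limits every linear approximation method.

The article is organized as follows.
In \autoref{sec:semigroup} we collect properties of orthogonal polynomial spaces and of the associated semigroup.
In \autoref{sec:multipliers} we prove upper and lower bounds for finitely supported spectral multipliers.
The main construction is in \autoref{sec:tails}, which can be read independently of those two sections.
In \autoref{sec:main} we prove the four theorems and close with some remarks.

Throughout, $p$ and $q$ are conjugate exponents, all measures are probability measures and functions are complex-valued unless stated otherwise.
The letters $c$ and $C$ denote positive constants that depend at most on $q$ and may change from line to line.

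\section{Orthogonal polynomials and the associated semigroup}\label{sec:semigroup}

Put $\kappa:=d+2\alpha+2$, and note that $N\kappa\leq2\lambda_N$ when $d\geq2$.
Under $\mu$,
\begin{equation}\label{beta}
x_1^2+\dots+x_m^2 \ \text{ has the law }\ \mathrm{Beta}\Bigl(\frac m2,\frac{\kappa-m}2\Bigr), \qquad 1\leq m\leq d,
\end{equation}
whose mean is $m/\kappa$ and whose variance is at most $2m/\kappa^2$.
Let $\proj_k:=S_k-S_{k-1}$, with $S_{-1}=0$, and
\begin{gather*}
Lu:=-\Delta u+\sum_{i,j}x_ix_j\partial_i\partial_ju+(d+2\alpha+1)\,x\cdot\nabla u,\\
\Gamma(u,v):=\nabla u\cdot\nabla v-(x\cdot\nabla u)(x\cdot\nabla v),\qquad \Gamma(u):=\Gamma(u,\bar u)\leq\abs{\nabla u}^2.
\end{gather*}
Then $L\proj_k=\lambda_k\proj_k$ and
\begin{equation}\label{parts}
\int (Lu)\,v\dd\mu=\int\Gamma(u,v)\dd\mu \qquad\text{for all } u,v\in\CC^\infty(\overline{B^d});
\end{equation}
see \cite[\S~5.2]{DunklXu} and \cite[\S~2]{Figueroa}.
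The operators $e^{-tL}=\sum_ke^{-t\lambda_k}\proj_k$ form the symmetric Markov semigroup of this Dirichlet form.
They preserve $\CC^\infty(\overline{B^d})$, because orthogonal expansions of smooth functions decay faster than any power of the degree.

In the rest of this section $\alpha\geq0$.
Then $\mu$ is log-concave, so for $q\geq2$ there is $B=B(q)\geq2$ with $\norm{P}_q\leq B^k\norm{P}_2$ for all $P\in\poly^d_k$ \cite{Bourgain,CW}.
Using duality when $q<2$, we obtain for all $1<q<\infty$
\begin{equation}\label{projBound}
\norm{\proj_ku}_q\leq B^k\norm{u}_q.
\end{equation}

\begin{lemma}\label{lem:gradient}
Let $t>0$.
\begin{enumerate}
\item\label{it:pointwise} If $\varphi\in\CC^\infty(\overline{B^d})$ is positive and $1<r<\infty$, then
\begin{equation*}
t\,\Gamma(e^{-tL}\varphi)\leq \frac{r}{r-1}\,(e^{-tL}\varphi)\,(e^{-tL}\varphi^r)^{1/r}.
\end{equation*}
\item\label{it:pseudo} If $u\in\CC^\infty(\overline{B^d})$, then $\norm{u-e^{-tL}u}_q\leq C\sqrt{t}\,\norm{\Gamma(u)^{1/2}}_q$.
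\end{enumerate}
\begin{proof}
Lift the ball to the upper hemisphere by $x_{d+1}=(1-\abs{x}^2)^{1/2}$.
Then $-L$ becomes the spherical Laplacian with weight $x_{d+1}^{2\alpha+1}$.
As $-\log x_{d+1}$ is geodesically convex, the curvature condition $CD(0,\infty)$ holds on the algebra $\CC^\infty(\overline{B^d})$.
It implies the reverse local logarithmic Sobolev inequality \cite[Th.~5.5.2]{BGL}: with $v=e^{-tL}\varphi$,
\begin{equation*}
t\,\Gamma(v)/v\leq e^{-tL}(\varphi\log\varphi)-v\log v.
\end{equation*}
Let $V=(e^{-tL}\varphi^r)^{1/r}\geq v$.
By Jensen's inequality the right-hand side is at most $\frac{r}{r-1}v\log(V/v)\leq\frac{r}{r-1}V$, which is part \ref{it:pointwise}.

Taking $r=p$ we get $\norm{\Gamma(e^{-sL}\varphi)^{1/2}}_p\leq(q/s)^{1/2}\norm{\varphi}_p$.
So by \eqref{parts},
\begin{equation*}
\Bigl\lvert\int(u-e^{-tL}u)\varphi\dd\mu\Bigr\rvert=\Bigl\lvert\int_0^t\!\!\int\Gamma(u,e^{-sL}\varphi)\dd\mu\dd s\Bigr\rvert\leq2\sqrt{qt}\,\norm{\Gamma(u)^{1/2}}_q\norm{\varphi}_p.
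\end{equation*}
Smooth positive functions are dense among the nonnegative members of $\LL^p(\mu)$, and part \ref{it:pseudo} follows by duality.
\end{proof}
\end{lemma}

Let $\vartheta:=\pi\tau_q/2$ and let $\Sigma$ be the closed sector $\{\abs{\arg z}\leq\vartheta\}\cup\{0\}$.
Note that $\tan\vartheta=\abs{q-2}/(2\sqrt{q-1})$.
The next estimate is standard for diffusion operators; we include its proof.

\begin{lemma}\label{lem:resolvent}
For every polynomial $u$ and every $\zeta\in\mathbb{C}$, $\norm{(L-\zeta)u}_q\geq\dist(\zeta,\Sigma)\norm{u}_q$.
\begin{proof}
Assume $\norm{u}_q=1$ and let $w=(\abs{u}^2+\epsilon)^{(q-2)/2}$ with $\epsilon>0$.
Where $u\neq0$, write $\bar u\nabla u/\abs{u}=X+iY$ with real vectors $X$ and $Y$, and let $\langle\cdot,\cdot\rangle$ be the inner product with matrix $I-xx^{\mathsf T}$.
Then
\begin{equation*}
\Gamma(u,\bar uw)=w\bigl[(\tilde q-1)\langle X,X\rangle+\langle Y,Y\rangle+i(\tilde q-2)\langle X,Y\rangle\bigr],
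\end{equation*}
where $\tilde q=2+(q-2)\abs{u}^2/(\abs{u}^2+\epsilon)$ lies between $2$ and $q$.
By the Cauchy--Schwarz inequality this number belongs to $\Sigma$.
Using \eqref{parts} and letting $\epsilon\to0$, we find $z:=\int (Lu)\,\bar u\abs{u}^{q-2}\dd\mu\in\Sigma$.
H\"older's inequality gives $\norm{(L-\zeta)u}_q\geq\abs{z-\zeta}$.
\end{proof}
\end{lemma}

\section{Finitely supported spectral multipliers}\label{sec:multipliers}

In this section $\tau=\tau_q$.
We start by constructing a filtered version of $S_N$.

\begin{proposition}\label{pro:upper}
Let $\alpha\geq0$ and $N\in\Nat$.
There is a linear combination $T_N$ of $\proj_0,\dots,\proj_N$ such that, for all Lipschitz $u$,
\begin{equation*}
\norm{u-T_Nu}_q\leq CN^{\tau/2}\lambda_N^{-1/2}\norm{\Gamma(u)^{1/2}}_q.
\end{equation*}
\begin{proof}
For $q=2$ take $T_N=S_N$.
Let $q\neq2$; by density we may assume that $u$ is a polynomial.
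With $B$ from \eqref{projBound}, put $K=\log(2B)\geq1$ and
\begin{equation*}
\Lambda=\frac{\lambda_N}{KN^\tau},\qquad A=\frac{L}{\Lambda},\qquad g(\zeta)=\exp\bigl(2^{1/\tau}-(2+\zeta)^{1/\tau}\bigr),\qquad T_N=S_N\,g(A).
\end{equation*}
The polynomial $v=A(2+A)^{-1}u=\int_0^\infty2e^{-2t}(u-e^{-tA}u)\dd t$ satisfies $\norm{v}_q\leq C\Lambda^{-1/2}\norm{\Gamma(u)^{1/2}}_q$ by \autoref{lem:gradient}.
It therefore suffices to show that $\norm{u-T_Nu}_q\leq C\norm{v}_q$.

If $\zeta\in\Sigma-1$, then $\abs{\arg(2+\zeta)}\leq\vartheta-\sin\vartheta/\abs{2+\zeta}$, so $\re(2+\zeta)^{1/\tau}\geq c\abs{2+\zeta}^{1/\tau-1}$.
Hence $g$ decays faster than any power on $\Sigma-1$.
As $g(0)=1$, the function
\begin{equation*}
g_1(\zeta)=\frac{(2+\zeta)(1-g(\zeta))}{\zeta}-1-\frac{2}{2+\zeta}
\end{equation*}
is holomorphic for $\re\zeta>-2$ and is $O(\abs{\zeta}^{-2})$ at infinity in $\Sigma-1$.
The boundary of $\Sigma-1$ stays at distance at least $\sin\vartheta$ from $\Sigma$.
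Cauchy's formula on that boundary, applied in a finite-dimensional space $\poly^d_n$ containing $v$, and \autoref{lem:resolvent} give $\norm{g_1(A)v}_q\leq C\norm{v}_q$.
Thus
\begin{equation*}
\norm{u-g(A)u}_q=\norm{v+2(2+A)^{-1}v+g_1(A)v}_q\leq C\norm{v}_q.
\end{equation*}

For $k>N$ we have $\lambda_k/\Lambda\geq KN^\tau k/N$, whence $(\lambda_k/\Lambda)^{1/\tau}\geq Kk$ and $g(\lambda_k/\Lambda)\leq(2B)^{-k}$.
Also, $\proj_ku=(1+2\Lambda/\lambda_k)\proj_kv$.
By \eqref{projBound},
\begin{equation*}
\norm{g(A)u-T_Nu}_q\leq3\sum_{k>N}2^{-k}\norm{v}_q\leq3\norm{v}_q.\qedhere
\end{equation*}
\end{proof}
\end{proposition}

For Hermite expansions no multiplier does better.
Let $\gamma$ be the standard Gaussian measure on $\Real$ and let $H_j$ be its monic orthogonal polynomials.

\begin{proposition}\label{pro:Hermite}
Let $N\in\Nat$, $\epsilon>0$ and $b_0,\dots,b_N\in\mathbb{C}$.
Suppose that for all polynomials $f=\sum_jf_jH_j$ and $g=\sum_jg_jH_j$,
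\begin{equation}\label{HermiteHyp}
\Bigl\lvert\int fg\dd\gamma-\sum_{j=0}^Nb_jf_jg_j\Bigr\rvert\leq\epsilon\,\norm{f'}_{\LL^q(\gamma)}\norm{g}_{\LL^p(\gamma)}.
\end{equation}
Then $\epsilon\geq cN^{(\tau-1)/2}$.
\begin{proof}
For $a\in\mathbb{C}$ the series $e_a(y):=e^{ay-a^2/2}=\sum_ja^jH_j(y)/j!$ and its derivative converge in every $\LL^r(\gamma)$, $r<\infty$, and
\begin{equation*}
\norm{e_a}_{\LL^r(\gamma)}=\exp\bigl(\tfrac12(r-1)(\re a)^2+\tfrac12(\im a)^2\bigr).
\end{equation*}
So \eqref{HermiteHyp} applies to $f=e_a$ and $g=e_b$.
Take $a=\xi/q+i\eta$ and $b=\xi/p-i\eta$ with $\xi,\eta\in\Real$.
Then
\begin{equation*}
z:=ab=\frac{\xi^2}{pq}+\eta^2+i\xi\eta\Bigl(\frac1p-\frac1q\Bigr)
\end{equation*}
ranges over all of $\Sigma$.
Moreover $\int e_ae_b\dd\gamma=e^z$, $\norm{e_a}_{\LL^q(\gamma)}\norm{e_b}_{\LL^p(\gamma)}=\abs{e^z}$ and $\abs{a}\leq C\abs{z}^{1/2}$.
Let $P(z)=\sum_{j\leq N}b_jz^j/j!^2$ and $M(z)=e^{-z}P(z)$.
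With $\ell=(2C\epsilon)^{-2}$ we have shown that
\begin{equation}\label{sectorBound}
\abs{1-M(z)}\leq\tfrac12\abs{z/\ell}^{1/2}\qquad(z\in\Sigma).
\end{equation}

We must prove $\ell\leq CN^{1-\tau}$, and may assume $\ell\geq1$.
Then $\abs{P}\leq e^{2N}$ on $[0,N]$.
By Bernstein's bound for the growth of a polynomial off an interval, $\abs{P(z)}\leq e^{2N}(7K)^N$ if $\abs{z}=KN$ and $K\geq1$.
Hence, for $K=K(q)$ large enough, $\abs{M}\leq e^{-N}$ on the arc $\Sigma\cap\{\abs{z}=KN\}$.
By \eqref{sectorBound} this forces $\ell<KN$, which settles the case $q=2$.

Let $q\neq2$.
The function $G(z)=M(z)/(1+z/\ell)$ is bounded by $3/2$ on $\Sigma$ and by $e^{-N}$ on the arc, and $\abs{G(\ell)}\geq1/4$.
The harmonic function $\re\,(z/KN)^{1/\tau}$ vanishes on $\partial\Sigma$ and is at most $1$ on the arc.
The maximum principle gives $\log\frac14\leq\log\frac32-N(\ell/KN)^{1/\tau}$, as required.
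\end{proof}
\end{proposition}

\section{Functions of small energy close to tail spaces}\label{sec:tails}

In this section $1<p<2<q<\infty$.
We work on tori $\TT^n$ with Haar probability measure, for which we use the symbols $\EE$ and $\PP$, and we identify $\theta\in\TT=\Real/2\pi\mathbb{Z}$ with $e^{i\theta}$.
Let $\tail_k$ be the span of the characters $e^{i\nu\cdot\theta}$ for which $\nu\in\{-1,0,1\}^n$ has at least $k$ nonzero entries.
It is closed under conjugation.
The product of a member of $\tail_k$ and a member of $\tail_l$ in disjoint sets of variables lies in $\tail_{k+l}$.

We call \emph{phase} a smooth function on $\TT^n$ of the form $F(\theta)=e^{i\theta_1}\tilde F(\theta_2,\dots,\theta_n)$ with $\abs{\tilde F}=1$, and we put
\begin{equation*}
\en(F):=\EE\abs{\nabla F}^2\geq1,\qquad \dist_k(F):=\min_{h\in\tail_k}\norm{F-h}_p.
\end{equation*}
Conditioning on $\theta_2,\dots,\theta_n$ shows that a phase $F$ is uniformly distributed on the circle and independent of $\abs{\nabla F}$.
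Given phases $F$ on $\TT^n$ and $G$ on $\TT^m$, we define phases on $(\TT^m)^n$ and $(\TT^n)^r$ by
\begin{equation*}
F\circ G:=F\bigl(G(\theta^1),\dots,G(\theta^n)\bigr),\qquad F^{\otimes r}:=F(\theta^1)\dotsm F(\theta^r).
\end{equation*}

\begin{lemma}\label{lem:operations}
Let $F$ and $G$ be as above, let $k,l\in\Nat$ and let $r\in\Nat$ be even.
\begin{enumerate}
\item\label{it:energy} $\en(F\circ G)=\en(F)\en(G)$ and $\en(F^{\otimes r})=r\en(F)$.
\item\label{it:compose} If $\dist_k(F)\leq1/20$ and $\dist_l(G)\leq1/(100n)$, then $\dist_{kl}(F\circ G)\leq1/10$.
\item\label{it:amplify} If $\dist_k(F)\leq1/10$, then $\dist_{rk/2}(F^{\otimes r})\leq2^{-r/2}$.
\end{enumerate}
\begin{proof}
Part \ref{it:energy} follows from the chain rule and the independence just noted.

For part \ref{it:compose}, let $h\in\tail_k$ and $g\in\tail_l$ be closest to $F$ and $G$, respectively.
Define $J,R\colon\LL^p(\TT)\to\LL^p(\TT^m)$ by
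\begin{equation*}
Jf=f(G),\qquad Rf=\hat f(1)\,(g-G)+\hat f(-1)\,\overline{(g-G)}.
\end{equation*}
Then $J$ is an isometry and $\norm{R}\leq1/(50n)$.
The operator $J+R$ maps $1$, $e^{i\theta}$ and $e^{-i\theta}$ to $1$, $g$ and $\bar g$, so $(J+R)^{\otimes n}h\in\tail_{kl}$.
By Fubini's theorem, the norm of a tensor product of operators between $\LL^p$ spaces is at most the product of their norms.
Since $F\circ G=J^{\otimes n}F$,
\begin{equation*}
\norm{F\circ G-(J+R)^{\otimes n}h}_p\leq\norm{F-h}_p+\bigl((1+\norm{R})^n-1\bigr)\norm{h}_p\leq\tfrac1{20}+\tfrac{21}{20}(e^{1/50}-1)<\tfrac1{10}.
\end{equation*}

For part \ref{it:amplify}, write $F=h+e$ with $h\in\tail_k$ and $\norm{e}_p\leq1/10$, and expand $F^{\otimes r}$.
The terms with at least $r/2$ factors $h$ lie in $\tail_{rk/2}$.
There are at most $2^r$ other terms, each of norm at most $(\frac1{10}\cdot\frac{11}{10})^{r/2}$.
\end{proof}
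\end{lemma}

To profit from these operations we need one phase with $\dist_k(F)\leq1/20$ and $k>2\en(F)$.
On $\TT^m$ we introduce an almost Gaussian variable and its Riesz products,
\begin{equation*}
y:=\sqrt{\frac2m}\sum_{j=1}^m\cos\theta_j,\qquad R_a:=\prod_{j=1}^m\Bigl(1+a\sqrt{\frac2m}\cos\theta_j\Bigr)\quad(a\in\mathbb{C}).
\end{equation*}
Note that $\abs{\nabla y}^2\leq2$.
A comparison of power series gives $\EE e^{ay}\leq e^{a^2/2}$ for real $a$.
Let $R_a^{<k}$ be the sum of the terms of $R_a$ of degree less than $k$ in $a$.

\begin{lemma}\label{lem:Riesz}
Let $a\in\mathbb{C}$ and $k\in\Nat$.
\begin{enumerate}
\item\label{it:low} $R_a-R_a^{<k}\in\tail_k$, $\norm{R_a}_2^2\leq e^{\abs{a}^2}$ and $\norm{R_a^{<k}}_2^2\leq2^ke^{\abs{a}^2/2}$.
\item\label{it:CLT} If $\abs{a}\leq\sqrt m/4$, then $\norm{R_a-e^{ay-a^2/2}}_2\leq Ce^{C\abs{a}^2}m^{-1/2}$ with $C$ absolute.
\end{enumerate}
\begin{proof}
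The term of degree $j$ in $a$ lies in $\tail_j$, and its squared $\LL^2$ norm is $\binom mj\abs{a}^{2j}m^{-j}\leq\abs{a}^{2j}/j!$.
These terms are mutually orthogonal, and $\abs{a}^{2j}\leq2^k(\abs{a}^2/2)^j$ for $j<k$.
This gives part \ref{it:low}.
Expanding the logarithms of the factors, we get $R_a=e^{ay-a^2/2+\eta}$ with
\begin{equation*}
\eta=-\frac{a^2}{2m}\sum_{j=1}^m\cos2\theta_j+O(\abs{a}^3m^{-1/2}).
\end{equation*}
Thus $\abs{\eta}\leq C\abs{a}^2$ and $\norm{\eta}_4\leq C(\abs{a}^2+\abs{a}^3)m^{-1/2}$.
Part \ref{it:CLT} follows from $\abs{e^\eta-1}\leq\abs{\eta}e^{\abs{\eta}}$, $\norm{e^{ay}}_4\leq e^{2\abs{a}^2}$ and H\"older's inequality.
\end{proof}
\end{lemma}

The next lemma is the heart of the construction.

\begin{lemma}\label{lem:seed}
Let $2<q\leq3$.
There exist $k,n_0\in\Nat$ and a phase $F$ on $\TT^{n_0}$ such that
\begin{equation*}
\dist_k(F)\leq\tfrac1{20},\qquad k\geq4\en(F),\qquad k+\log n_0\leq e^{C/\tau_q},
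\end{equation*}
with $C$ absolute.
\begin{proof}
Let $M\geq3$ be a large absolute constant, to be fixed at the end.
In this proof all other constants are absolute and independent of $M$.
Put
\begin{equation*}
\omega=\frac1p-\frac12\in\Bigl(0,\frac16\Bigr],\qquad s=e^{\pi M/\omega},\qquad k=\lfloor M^2s^2/4\rfloor,\qquad m=\lceil e^{s^5}\rceil,
\end{equation*}
so that $s\geq e^{6\pi M}$ is large.
On $\TT^m$ let $t=s(y-s)$.

\emph{Step 1: The phase.}
Let $\varpi=s^{-1}e^{-s^2/2}$.
By the Berry--Esseen theorem, whose error $Cm^{-1/2}$ is negligible compared with $\varpi$,
\begin{equation*}
c\varpi\leq\PP(1\leq t\leq2)\leq\PP(0\leq t\leq3)\leq C\varpi.
\end{equation*}
Fix a real $\psi\in\CC_c^\infty(0,3)$ with $\psi=\pi$ on $[1,2]$, and let
\begin{equation*}
\varphi=e^{i\psi}-1\in\CC_c^\infty(0,3),\qquad X=e^{i\psi(t)}=1+\varphi(t),\qquad b=\EE X.
\end{equation*}
If $t'$ is an independent copy of $t$, then $\abs{b}^2=\EE\cos(\psi(t)-\psi(t'))\leq1-c\varpi$, because $\PP(t\leq0)\geq1/2$.
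We can therefore choose $n\in\Nat$ with
\begin{equation}\label{nChoice}
n\leq C/\varpi=Cse^{s^2/2}\qquad\text{and}\qquad\abs{b}^n\leq1/100.
\end{equation}
Subscripts $1,\dots,n$ will denote copies of a function in disjoint blocks of $m$ variables.
With one further variable $\theta_0$, listed first, we define on $\TT^{n_0}$, $n_0=1+nm$, the phase
\begin{equation*}
F=e^{i\theta_0}X_1\dotsm X_n.
\end{equation*}
Its energy satisfies
\begin{equation}\label{seedEnergy}
\en(F)\leq1+2ns^2\norm{\psi'}_\infty^2\PP(0\leq t\leq3)\leq Cs^2.
\end{equation}

\emph{Step 2: Analytic continuation.}
We give $\LL^p(\TT^m)$ the equivalent norm
\begin{equation*}
\norm{e}_*:=\inf\bigl\{n^{1/2}\norm{e'}_2+n^{1/p}\norm{e''}_p : e=e'+e''\bigr\}.
\end{equation*}
For $\sigma=\rho+iv$ let $D(\sigma)$ be the distance from $e^{\sigma t}$ to $\tail_k$ in this norm.
It is the norm of an entire function with values in a quotient Banach space, so $\log D$ is subharmonic.
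We consider the strip $1/2\leq\rho\leq1/p$.
There $\abs{e^{\sigma t}}^2\leq e^t$ where $t\leq0$, and $\abs{e^{\sigma t}}^p\leq e^t$ where $t>0$.
Since $n\,\EE e^t\leq ne^{-s^2/2}\leq Cs$,
\begin{equation}\label{stripBound}
D(\sigma)\leq Cs\qquad\text{on the whole strip}.
\end{equation}

Now let $M\leq\abs{v}\leq s$ and $a=s\sigma$.
We have $e^{\sigma t}=e^{a^2/2-\sigma s^2}e^{ay-a^2/2}$.
As $1/2\leq\rho\leq2/3$, the first factor has modulus at most $e^{-s^2(3/8+v^2/2)}$, and $\abs{a}^2/4\leq s^2(1/9+v^2/4)$.
By \autoref{lem:Riesz} and \eqref{nChoice},
\begin{equation}\label{highBound}
\begin{split}
D(\sigma)&\leq n^{1/2}e^{-s^2(3/8+v^2/2)}\bigl(2^{k/2}e^{s^2(1/9+v^2/4)}+Ce^{Cs^4}m^{-1/2}\bigr)\\
&\leq C\,2^{k/2}e^{-M^2s^2/4}+Ce^{-s^2}\leq Ce^{-s^2}.
\end{split}
\end{equation}
Here we used $\frac14+\frac19<\frac38$, $2^{k/2}\leq e^{M^2s^2/8}$ and $M\geq3$.

On the rectangle $1/2\leq\rho\leq1/p$, $\abs{v}\leq M$, the harmonic function
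\begin{equation*}
H(\sigma)=\sin\Bigl(\frac{\pi(\rho-1/2)}{\omega}\Bigr)\frac{\cosh(\pi v/\omega)}{\cosh(\pi M/\omega)}
\end{equation*}
vanishes on the vertical sides and is at most $1$ on the horizontal ones.
By \eqref{stripBound}, \eqref{highBound} and the maximum principle, $D\leq Cs\,e^{-s^2H}$ in the rectangle.
On the middle line $\rho=\rho_0:=1/2+\omega/2$ we have $H\geq e^{-\pi M/\omega}=1/s$.
Together with \eqref{highBound} this gives
\begin{equation}\label{midBound}
D(\rho_0+iv)\leq Cs\,e^{-s}\qquad(\abs{v}\leq s).
\end{equation}

By Fourier inversion, $\varphi(t)=\int_\Real\chi(v)e^{(\rho_0+iv)t}\dd v$ with $\abs{\chi(v)}\leq C(1+\abs{v})^{-3}$.
We use \eqref{midBound} for $\abs{v}\leq s$ and \eqref{stripBound} for $\abs{v}>s$, and find that $\varphi(t)$ is at distance at most $C/s$ from $\tail_k$ in the norm $\norm{\cdot}_*$.
Members of $\tail_k$ have mean zero, and subtracting the mean at most doubles $\norm{\cdot}_*$.
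Hence
\begin{equation}\label{oneBlock}
X=b+h+e,\qquad h\in\tail_k,\qquad\EE e=0,\qquad\norm{e}_*\leq C/s.
\end{equation}

\emph{Step 3: Passing to the product.}
Since $\abs{X}=1$, we have $b+h=X(1+\xi)$, where $\xi=-e\overline X$ and $\norm{\xi}_*\leq C/s$.
The function $\varphi(t)$ is bounded by $2$ and vanishes outside an event of probability at most $C/n$.
So by \eqref{oneBlock} and H\"older's inequality,
\begin{equation*}
\abs{\EE\xi}=\abs{\EE\, e\,\overline{\varphi(t)}}\leq\norm{e}_*\max\bigl(n^{-1/2}\norm{\varphi(t)}_2,\,n^{-1/p}\norm{\varphi(t)}_q\bigr)\leq\frac{C}{ns}.
\end{equation*}
Thus $1+\xi=(1+\EE\xi)(1+\zeta)$, where $\EE\zeta=0$, $\norm{\zeta}_*\leq C/s$ and $\abs{(1+\EE\xi)^n-1}\leq C/s$.

Uniformly for $3/2\leq p\leq2$, the function $\Psi(z)=\abs{1+z}^p-1-p\re z$ is comparable to $\min(\abs{z}^2,\abs{z}^p)$ on $\mathbb{C}$.
In particular $\Psi(z'+z'')\leq C(\abs{z'}^2+\abs{z''}^p)$, which gives $n\,\EE\Psi(\zeta)\leq C/s$.
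The product $Z=\prod_{j=1}^n(1+\zeta_j)$ has mean $1$, so by independence
\begin{equation*}
\EE\Psi(Z-1)=\EE\abs{Z}^p-1=(1+\EE\Psi(\zeta))^n-1\leq C/s.
\end{equation*}
It follows that $\norm{Z-1}_p\leq Cs^{-1/2}$, and therefore
\begin{equation*}
\Bigl\lVert\prod_{j=1}^n(b+h_j)-\prod_{j=1}^nX_j\Bigr\rVert_p=\norm{(1+\EE\xi)^nZ-1}_p\leq Cs^{-1/2}.
\end{equation*}
Finally, $\prod_j(b+h_j)-b^n\in\tail_k$, and multiplication by $e^{i\theta_0}$ preserves this.
By \eqref{nChoice}, $\dist_k(F)\leq1/100+Cs^{-1/2}$.

We now fix $M$ so large that this is at most $1/20$ and, in view of \eqref{seedEnergy}, that $k\geq4\en(F)$.
Since $\tau_q\leq1-2/q=2\omega$, we also have $k+\log n_0\leq3s^5\leq3e^{10\pi M/\tau_q}$.
\end{proof}
\end{lemma}

When $q$ is large a simpler phase is more efficient.

\begin{lemma}\label{lem:seedLarge}
Let $q$ be large enough, $m=\lceil2q\rceil$ and $k=\lfloor\sqrt q\rfloor$.
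Then the phase $F=e^{i\theta_0}e^{5iy}$ on $\TT^{1+m}$ satisfies $\en(F)\leq51$ and $\dist_k(F)\leq1/20$.
\begin{proof}
The energy bound follows from $\abs{\nabla y}^2\leq2$.
For real $a$ with $\abs{a}\leq\sqrt q$ we have $R_a\geq0$ and $\EE R_a=1$, so $\norm{R_a}_p\leq\norm{R_a}_1^{1-2/q}\norm{R_a}_2^{2/q}\leq e$.
As a function with values in $\LL^p/\tail_k$, the map $a\mapsto R_a$ is a polynomial of degree less than $k$.
By Bernstein's growth bound, its norm at $a=5i$ is at most $e^{1+5k/\sqrt q}\leq e^6$.
Now $e^{5iy}=e^{-25/2}e^{ay-a^2/2}$ for $a=5i$, so \autoref{lem:Riesz} gives $\dist_k(F)\leq e^{-13/2}+Cq^{-1/2}$ with $C$ absolute.
\end{proof}
\end{lemma}

We can now iterate.

\begin{proposition}\label{pro:torus}
For every $q\in(2,\infty)$ there is $\delta_q\in(0,1)$, with $\delta_q\geq c_0\tau_q$ for an absolute $c_0>0$ and $\delta_q\to1$ as $q\to\infty$, such that the following holds.
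For every $N\in\Nat$ there are $D\leq CN^C$, a smooth $U\colon\TT^D\to[-1,1]$ and a real-valued $h\in\tail_{N+1}$ with
\begin{equation*}
\EE U^2\geq0.48,\qquad\norm{U-h}_p\leq0.02,\qquad\norm{\nabla U}_\infty^2\leq CN^{1-\delta_q}.
\end{equation*}
\begin{proof}
Let $F$ be a phase on $\TT^{n_0}$ with $\dist_k(F)\leq1/20$ and $k>2\en(F)$, and let $r=2\lceil\log_2(100n_0)\rceil$.
Define
\begin{equation*}
G_0=e^{i\theta},\qquad G_{j+1}=(F\circ G_j)^{\otimes r},\qquad k_j=(rk/2)^j.
\end{equation*}
By \autoref{lem:operations} and induction, $G_j$ is a phase in $(rn_0)^j$ variables with $\dist_{k_j}(G_j)\leq1/(100n_0)$ and
\begin{equation*}
\en(G_j)=(r\en(F))^j=k_j^{1-\delta},\qquad\text{where}\qquad\delta=\frac{\log\bigl(k/(2\en(F))\bigr)}{\log(rk/2)}\in(0,1).
\end{equation*}
For $q\leq3$, the phase of \autoref{lem:seed} gives $\delta\geq c_0\tau_q$.
The one built for $q=3$ also serves for all $q>3$, because then $\norm{\cdot}_p\leq\norm{\cdot}_{3/2}$; so the same bound holds for all $q>2$ after decreasing $c_0$.
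For large $q$, the phase of \autoref{lem:seedLarge} gives $1-\delta=O(\log\log q/\log q)$.
We use whichever is better and call the resulting exponent $\delta_q$.

Given $N$, let $j$ be the least integer with $k_j>N$, and put $G=G_j$ and $D=(rn_0)^j$.
Then $k_j\leq CN$, $D\leq CN^C$ and $\en(G)\leq CN^{1-\delta_q}$.
Let $h$ be the real part of a member of $\tail_{k_j}$ closest to $G$, and let $U=e^{t\Delta}\re G$ with $t=10^{-4}/\en(G)$.
Then $\abs{U}\leq1$, and differentiating the Gaussian kernel gives $\abs{\nabla U}^2\leq1/(2t)$.
By Parseval's identity, $\norm{U-\re G}_2^2\leq t\,\en(G)=10^{-4}$.
The claims follow, since $\EE(\re G)^2=1/2$ and $\norm{\re G-h}_p\leq0.01$.
\end{proof}
\end{proposition}

\section{Proofs of the main results}\label{sec:main}

We first carry \autoref{pro:torus} over to the ball, to Gauss space and to the cube.

\begin{proof}[Proof of \autoref{thm:best}]
Take $D$, $U$ and $h$ from \autoref{pro:torus}, let $m=800D$ and suppose that $d\geq mD$.
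Split the first $mD$ coordinates of $x\in B^d$ into blocks $x^1,\dots,x^D\in\Real^m$.
By rotation invariance, the directions $x^j/\abs{x^j}$ are independent and uniformly distributed under $\mu$.
They are also independent of the lengths $\abs{x^j}$ and the remaining coordinates.

Let $\Phi_m$ be the distribution function of the first coordinate of a uniform point on the unit sphere of $\Real^m$.
Its derivative is at most $\sqrt m$.
With $\rho^2=m/(2\kappa)$, put
\begin{equation*}
\theta_j=2\pi\Phi_m\Bigl(\frac{x^j_1}{\abs{x^j}}\Bigr),\qquad\tilde\theta_j=2\pi\Phi_m\Bigl(\frac{x^j_1}{\max(\abs{x^j},\rho)}\Bigr),\qquad u=U(\tilde\theta).
\end{equation*}
Then $\theta$ is uniformly distributed on $\TT^D$.
Each $\tilde\theta_j$ is a $2\pi\sqrt{2\kappa}$-Lipschitz function of its own block, so
\begin{equation}\label{uLip}
\norm{\nabla u}_\infty^2\leq C\kappa N^{1-\delta_q}\leq C\lambda_NN^{-\delta_q}.
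\end{equation}
By \eqref{beta} and Chebyshev's inequality, $\mu(\theta\neq\tilde\theta)\leq8D/m=0.01$.

A monomial of degree at most $N$ involves at most $N$ blocks, whereas each character appearing in $h$ involves at least $N+1$.
Integrating first over the direction of a block which occurs in the character but not in the monomial, we see that $h(\theta)$ is orthogonal to $\poly^d_N$.
Also, $\norm{h(\theta)}_p\leq1.02$.
So for every $P\in\poly^d_N$,
\begin{equation*}
1.02\,\norm{u-P}_q\geq\int u\,h(\theta)\dd\mu\geq\int U(\tilde\theta)\,U(\theta)\dd\mu-0.02\geq0.44.
\end{equation*}
Together with \eqref{uLip} this proves the theorem.
\end{proof}

\begin{proof}[Proof of \autoref{thm:heat}]
Take $D$, $U$ and $h$ from \autoref{pro:torus} with $N=k$, and define $t$ by $4\pi t\norm{\nabla U}_\infty^2=10^{-2}$, so that $t\geq ck^{\delta_q-1}$.
In each setting we will find real functions $u$ and $f_0$, with $f_0$ in the $k$-th tail space, such that
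\begin{equation}\label{transfer}
0.47\leq\norm{u}_p\leq1,\qquad\norm{u-f_0}_p\leq0.03,\qquad\norm{u-e^{-t\num}u}_2\leq0.11.
\end{equation}
This suffices.
Indeed, $f=t^{-1}\int_0^te^{-s\num}f_0\dd s$ lies in the $k$-th tail space.
Since $\norm{u-e^{-s\num}u}_2$ increases with $s$, we have $\norm{f-u}_p\leq0.14$ and $\norm{f}_p\geq0.33$.
On the other hand, $\norm{\num f}_p=t^{-1}\norm{f_0-e^{-t\num}f_0}_p\leq3/t$.

In Gauss space $\Real^D$, let $\Phi$ be the standard normal distribution function and put $\theta_j=2\pi\Phi(x_j)$, $u=U(\theta)$ and $f_0=h(\theta)$.
Then $\theta$ is uniform on $\TT^D$, and $f_0$ lies in the tail space by the argument in the previous proof.
The first two conditions in \eqref{transfer} hold strictly, because $\norm{u}_p\geq\EE U^2$.
If $x$ and $x'$ are standard Gaussian vectors with correlation $e^{-t}$, then
\begin{equation}\label{noise}
\EE\abs{u(x)-u(x')}^2=2\langle u-e^{-t\num}u,u\rangle\leq2t\norm{\nabla u}_2^2\leq10^{-2}.
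\end{equation}
Since $e^{-t\num}u(x)=\EE[u(x')\mid x]$, the third condition follows by Jensen's inequality.

On $\{-1,1\}^{mD}$, let $x_j$ be $m^{-1/2}$ times the sum of the $j$-th block of $m$ signs, and define $\theta$ and $u$ by the same formulas.
Obtain $f_0$ from $h(\theta)$ by replacing each factor $e^{\pm i\theta_j}$ of each character with $e^{\pm i\theta_j}-\EE e^{\pm i\theta_j}$.
Then $f_0$ is real and lies in the tail space.
Now let $m\to\infty$.
By the central limit theorem the subtracted means tend to zero.
Moreover, the vectors $x$ and $x'$ built from two points of the cube with correlation $e^{-t}$ converge in law to the Gaussian pair in \eqref{noise}.
As $U(\theta)$ and $h(\theta)$ are bounded continuous functions of $x$, \eqref{transfer} holds for large $m$.
\end{proof}

We turn to the two remaining theorems.

\begin{proof}[Proof of \autoref{thm:linear}]
Part \ref{it:upper} is contained in \autoref{pro:upper}.
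For part \ref{it:lower}, fix $N$ and $\epsilon>0$.
Suppose that along a sequence $d\to\infty$, with $\alpha=\alpha(d)$ arbitrary, there are linear maps $T$ into $\poly^d_N$ with $\norm{u-Tu}_q\leq\epsilon\kappa^{-1/2}\norm{\nabla u}_q$ for all polynomials $u$.
Since $N\kappa\leq2\lambda_N$, it is enough to show that $\epsilon\geq cN^{(\tau_q-1)/2}$.

Let $\mathcal B(u,v)$ be the average of $\int T(u\circ O)\,(v\circ O)\dd\mu$ over all orthogonal matrices $O$.
This is a rotation invariant bilinear form on polynomials, and
\begin{equation}\label{form}
\Bigl\lvert\int uv\dd\mu-\mathcal B(u,v)\Bigr\rvert\leq\epsilon\kappa^{-1/2}\norm{\nabla u}_q\norm{v}_p.
\end{equation}
Put $y=\sqrt\kappa\,x_1$ and $\varrho=\kappa\abs{x}^2/d$.
The harmonic projection of $y^j$ (see \cite[Ch.~1]{DaiXu}) is the homogeneous harmonic polynomial
\begin{equation*}
Y_j=\sum_{0\leq i\leq j/2}\frac{(-1)^i\,j!}{2^i\,i!\,(j-2i)!}\,y^{j-2i}\varrho^i\prod_{l=1}^i\frac{d}{d+2j-2-2l}.
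\end{equation*}
Harmonics of different degrees span inequivalent irreducible representations of the orthogonal group, so $\mathcal B(Y_j,Y_l)=0$ for $j\neq l$.
Also, $Y_j$ is orthogonal to $\poly^d_{j-1}$, so $\mathcal B(Y_j,Y_j)=0$ for $j>N$.

Let $d\to\infty$.
By \eqref{beta}, $1\leq\int\varrho^i\dd\mu\leq\prod_{l<i}(1+2l/d)$ for all $i\in\Nat$, so $\norm{\varrho-1}_r\to0$ for every finite $r$.
Consequently $y=\sqrt{\varrho d}\,x_1/\abs{x}$ converges in law to $\gamma$, with all its moments.
Moreover $\kappa^{-1/2}\abs{\nabla y}=1$ and $\kappa^{-1/2}\abs{\nabla\varrho}=2\sqrt{\varrho/d}$.
When $\varrho$ and the product over $l$ are replaced by $1$, the formula for $Y_j$ becomes that for $H_j(y)$.
Hence, given polynomials $f=\sum f_jH_j$ and $g=\sum g_jH_j$, the polynomials $u=\sum f_jY_j$ and $v=\sum g_jY_j$ satisfy
\begin{equation*}
\int uv\dd\mu\to\int fg\dd\gamma,\qquad\kappa^{-1/2}\norm{\nabla u}_q\to\norm{f'}_{\LL^q(\gamma)},\qquad\norm{v}_p\to\norm{g}_{\LL^p(\gamma)}.
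\end{equation*}
By \eqref{form} the numbers $\mathcal B(Y_j,Y_j)$, $j\leq N$, stay bounded, so they converge to some $b_j$ along a subsequence.
In the limit \eqref{form} becomes \eqref{HermiteHyp}, and \autoref{pro:Hermite} completes the proof.
\end{proof}

\begin{proof}[Proof of \autoref{thm:small}]
In view of \autoref{thm:linear}, it is enough to obtain the exponent $\tau_{2q}$ for $N\geq2$.
Let $n=\lfloor N/2\rfloor$, so that $\lambda_n\geq\lambda_N/9$.
Given $t>0$ and a smooth $\varphi>0$ with $\norm{\varphi}_q=1$, put $g=(e^{-tL}\varphi)^{1/2}$.
Then $\norm{g}_{2q}\leq1$, and part \ref{it:pointwise} of \autoref{lem:gradient} with $r=q$ gives $\norm{\Gamma(g)^{1/2}}_{2q}^2\leq p/(4t)$.
Let $T_n$ be the operator of \autoref{pro:upper} for the exponent $2q$.
If $t=CN^{\tau_{2q}}/\lambda_N$ with $C$ large enough, then $\norm{g-T_ng}_{2q}\leq1/10$, and so
\begin{equation*}
E_N(e^{-tL}\varphi)_q\leq\norm{g^2-(T_ng)^2}_q\leq\tfrac1{10}\cdot\tfrac{21}{10}\leq\tfrac14.
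\end{equation*}
By density and by splitting into positive and negative parts, $E_N(e^{-tL}\varphi)_q\leq\frac12\norm{\varphi}_q$ for all real $\varphi\in\LL^q(\mu)$.

We may assume that $u$ is real and smooth.
Apply the last inequality to $\varphi=u-P$, where $P\in\poly^d_N$ is a real best approximation of $u$.
As $e^{-tL}$ preserves $\poly^d_N$, part \ref{it:pseudo} of \autoref{lem:gradient} yields
\begin{equation*}
E_N(u)_q\leq\norm{u-e^{-tL}u}_q+E_N\bigl(e^{-tL}(u-P)\bigr)_q\leq C\sqrt t\,\norm{\nabla u}_q+\tfrac12E_N(u)_q.\qedhere
\end{equation*}
\end{proof}

\begin{remark}[Lipschitz functions in Gauss space]
For the Gaussian measure in any dimension, every $1$-Lipschitz function is within $N^{-1/2}$ in $\LL^2$ of a polynomial of degree $N$.
Pairing the functions $u$ and $f_0$ in the proof of \autoref{thm:heat} shows that in $\LL^q$, $q>2$, some $1$-Lipschitz function of at most $CN^C$ variables is at distance at least $cN^{(\delta_q-1)/2}$ from all such polynomials.
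\end{remark}

\begin{remark}[On the optimality of the exponents]
Let $\delta_q^*$ be the infimum of the exponents $\delta\geq0$ for which $E_N(u)_q\leq CN^{\delta/2}\lambda_N^{-1/2}\norm{\nabla u}_q$ holds with $C$ independent of $N$, $d$, $\alpha\geq0$ and $u$.
We have shown that $c_0\tau_q\leq\delta_q^*\leq\tau_q$ for $q>2$, that $\delta_q^*\to1$ as $q\to\infty$, and that $\delta_q^*\leq\min(\tau_q,\tau_{2q})<0.22$ for $q<2$.
We do not know the exact value of $\delta_q^*$ for any $q\neq2$.
Nor do we settle \eqref{conjecture} for $p>2$: the strip $1/2\leq\re\sigma\leq1/p$ on which \autoref{lem:seed} depends is then empty.
\end{remark}

\subsection*{Conclusion}

The dimension-independent estimate \eqref{L2} does not extend to any $q>2$.
Best approximation then loses a power of the degree, and the heat smoothing conjecture fails by the corresponding power in the dual range $1<p<2$.
Linear methods lose a power for every $q\neq2$, and the filtered projectors of \autoref{pro:upper} lose as little as possible.

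\small
\normalsize

\end{document}
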